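\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm,cite,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bP}{\mathbf{P}}

\begin{document}

\title{Critical fluctuations at Hopf's bifurcation for an infinite lattice of oscillators with fixed noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
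\maketitle

\begin{abstract}
Copies of a dynamical system close to a supercritical Hopf's bifurcation are placed on the sites of $\Zd$, coupled to their neighbours and perturbed by independent multiplicative noises. The noise is small but fixed. No rotation symmetry, reversibility or order preservation is assumed. For $d\geq5$, under a global stability condition and a bound on the shear, the infinite system is proved to have a critical point. There the stationary correlations decay as $|x|^{2-d}$ and, in a frame rotating at a renormalized frequency, the fluctuations converge to the complex stochastic heat equation. Below the critical point relaxation is exponential. In the critical window the mean amplitude follows a complex Ginzburg--Landau equation with renormalized coefficients. This establishes, for these systems, the mean field critical behaviour predicted by Risler, Prost and J\"ulicher above four dimensions.
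\end{abstract}

{\bf Keywords} Hopf's bifurcation, critical fluctuations, interacting diffusions, renormalization, Gaussian free field.\\
{\bf Subjclass [2020]} 60K35, 60H10, 37G05, 82C27, 82C28.

\section{Introduction}

Noise smears out the Hopf's bifurcation of a finite dimensional system, and a sharp transition is recovered only in a limit. Aleandri and Dai Pra \cite{ADP} let the noise vanish at the critical parameter and describe the amplitude of the fluctuations by a universal diffusion, obtained by averaging over the fast angle. A similar averaging occurs in mean field particle systems \cite{DT}, where the effective noise vanishes as the number of particles grows.

The other limit in which a sharp transition is expected is that of infinitely many \emph{locally} coupled units, each with a noise of \emph{fixed} strength. The bifurcation should then become a critical point far from equilibrium. Risler, Prost and J\"ulicher \cite{RPJ1,RPJ2} studied it by a perturbative renormalization group. They take the noisy complex Ginzburg--Landau equation as the large scale description of the lattice, and predict mean field behaviour for $d>4$, see \cite[Section IV]{RPJ2}. The later physical literature is reviewed in \cite{FV}. No proof seems to have been published, in any dimension, that such a critical point exists.

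The nearest rigorous results are of three kinds. Ginzburg--Landau equations have been derived without noise \cite{Sch}, or in one dimension with a vanishing noise \cite{BHP,BBS}, and critical fluctuations of a non-reversible spin system have been obtained under fast stirring \cite{DL,CLT}. In these works the model changes with the scaling parameter. For a fixed model, Gaussian critical behaviour in high dimension is classical in equilibrium \cite{Ai,Fr,GK}, where the proofs start from the Gibbs measure. Finally, Gaussian limits are known for several supercritical stochastic equations \cite{MU,GL,CGT,PY}, in which no unknown critical parameter has to be located.

In this paper the critical point is constructed for $d\geq5$. The local vector field is $n$-dimensional and may contain quadratic terms, and the noise may be multiplicative and degenerate. The invariant measure is unknown, and so are the critical parameter and the frequency. The rotation symmetry of the limit is absent from the model and has to be derived.

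The proof is an induction over time scales for the expected amplitude, regarded as a function of the initial configuration. At each scale, crude bounds on the derivatives of the flow force this function to solve a closed equation up to a small error. The fast rotation forces the closed equation to be in normal form, and the normal form gives back the derivative bounds at the next scale. Inductions with running coefficients and power law errors come from the theory of random media \cite{BK,SZ,ABK}. The use of the martingale of conditional expectations as a coarse variable is borrowed from \cite{DG}, and the passage from the response kernel to the Gaussian limit is in the spirit of \cite{GL}.

Section \ref{sec:model} contains the model, a heuristic argument and the main result. The induction is set up in section \ref{sec:normal}. The reduction principle is proved in section \ref{sec:reduction}, the amplitude equation is identified in section \ref{sec:amplitude}, and the induction is closed in section \ref{sec:propagation}. The main result is deduced in section \ref{sec:proof}. Appendix \ref{appendix} contains the preliminary estimates and the analysis of the system without noise.

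\subsection{Notation}
Lattice sites are denoted by $x,y$ and points of $\R^n$ by $w$. On the lattice, $\Delta f(x)=\sum_{|y-x|=1}(f(y)-f(x))$, $\nabla^k$ is any $k$-fold nearest neighbour difference, and $e^{t\Delta}(x)$ is the heat kernel. The $L^q$ norm of a random variable is $\|\cdot\|_q$, while $\|\cdot\|_\infty$ is the supremum over $\Zd$. Derivatives are real derivatives, also for functions on $\CC$. Set
\[
G_t(x)=t^{-d/2}e^{-|x|/\sqrt t}\quad(t\geq1),\qquad G_t=G_1\quad(t\leq1).
\]
Then $G_s*G_t\leq CG_{s+t}$ for $s,t\geq1$. Constants never depend on $\epsilon$.

\section{The model and main result}\label{sec:model}

Let $B(x)$, $x\in\Zd$, be independent two-sided $m$-dimensional Brownian motions. Consider the $\R^n$-valued diffusions
\begin{equation}\label{eq:SDE}
\de X_t(x)=\big[\Delta X_t(x)+b(X_t(x),\mu)\big]\de t+\sqrt\epsilon\,\sigma(X_t(x))\,\de B_t(x)
\end{equation}
on the space $\XX$ of configurations of at most polynomial growth. Suppose that
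\begin{itemize}
\item[\textbf{H1.1}] $b$ is smooth and $b(0,\mu)=0$;
\item[\textbf{H1.2}] $A=\D b(0,0)$ has simple eigenvalues $\pm i\omega_0$, $\omega_0>0$, and its other eigenvalues have negative real part;
\item[\textbf{H1.3}] the eigenvalue of $\D b(0,\mu)$ near $i\omega_0$ is $i\omega_0+\gamma_0\mu+O(\mu^2)$, with $\Re\gamma_0>0$.
\end{itemize}
Fix a nonzero real-linear map $\Pi:\R^n\to\CC$ with $\Pi A=i\omega_0\Pi$, and let $\iota$ be its right inverse with values in the centre eigenspace. In a coordinate tangent to $\Pi$, the normal form of $b(\cdot,0)$ is $\dot z=i\omega_0z-c_0|z|^2z+O(|z|^4)$. Suppose that
\begin{itemize}
\item[\textbf{H1.4}] $\Re c_0>0$ and $|\Im c_0|\leq\sqrt3\,\Re c_0$.
\end{itemize}
The first inequality says that the bifurcation is supercritical. The second bounds the shear.

\subsection{Heuristic for the critical dimension}
Look at \eqref{eq:SDE} on distances $L$ and times $L^2$. The cubic term matters for amplitudes of order $L^{-1}$, while the noise produces amplitudes of order $L^{-(d-2)/2}$. For $d>4$ the second quantity is much smaller than the first. One therefore expects a deterministic nonlinear equation at amplitude $L^{-1}$ and a linear stochastic equation at amplitude $L^{-(d-2)/2}$.

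However, $X_t(x)$ itself keeps fluctuations of order $\sqrt\epsilon$, and through the nonlinearity these modify every coefficient. In particular the critical parameter and the frequency are shifted. They must be known to precision $o(L^{-2})$ as $L\to\infty$ with $\epsilon$ fixed, which no finite expansion in $\epsilon$ provides.

\subsection{Main result}
Two further groups of assumptions are made:
\begin{itemize}
\item[\textbf{H2.1}] $\sigma:\R^n\to\R^{n\times m}$ is smooth and bounded with all its derivatives;
\item[\textbf{H2.2}] the vector $\Pi\sigma(0)\in\CC^m$ is not zero;
\item[\textbf{H3.1}] locally uniformly in $\mu$, $w\cdot b(w,\mu)\leq C-|w|^4/C$, $v\cdot\D b(w,\mu)v\leq C|v|^2$, and $\D^3b$, $\partial_\mu\D b$ are bounded with all their derivatives;
\item[\textbf{H3.2}] there is a smooth convex $V$ with $V(w)>V(0)$ and $\D V(w)b(w,0)<0$ for $w\neq0$.
\end{itemize}
Assumption (\textbf{H3}) excludes a second attractor, which in infinite volume could nucleate and invade the lattice. All the assumptions on $b$ hold for $b(w,\mu)=(\mu+i\omega_0)w-c_0|w|^2w$ on $\CC$, with $c_0$ as in \textbf{H1.4}.

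\begin{theorem}\label{theor:Main}
Let $d\geq5$ and assume (\textbf{H1})--(\textbf{H3}). For every sufficiently small $\epsilon>0$ there exist $\mu_c,\omega,\Sigma\in\R$, $\alpha,c,\gamma\in\CC$ and a real-affine bijection $\zeta$ of $\CC$, with
\[
(\mu_c,\omega,\Sigma,\alpha,c,\gamma,\zeta)\to(0,\omega_0,|\Pi\sigma(0)|,1,c_0,\gamma_0,\mathrm{id})\quad\text{as }\epsilon\downarrow0,
\]
such that the following holds for $Z_t(x)=\zeta(\Pi X_t(x))$. In all the limits below $\epsilon$ is fixed.

\emph{(i) Relaxation.} There are $C,\mu_1>0$ such that, for $\mu\in[\mu_c-\mu_1,\mu_c]$, any two solutions driven by the same noise satisfy
\[
\|X_t(x)-X'_t(x)\|_2\leq Ct^{-1/2}e^{-(\mu_c-\mu)t/C},\qquad t\geq1.
\]
For these $\mu$ there is a unique invariant law on $\XX$.

\emph{(ii) Critical fluctuations.} At $\mu=\mu_c$ the stationary process has $\E Z_t(x)=0$ and
\begin{equation}\label{eq:twopoint}
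\E\big[Z_0(x)\overline{Z_0(0)}\big]\sim\frac{\epsilon\Sigma^2}{2\Re\alpha}\,\frac{\Gamma(d/2-1)}{4\pi^{d/2}}\,|x|^{2-d},\qquad|x|\to\infty.
\end{equation}
As $L\to\infty$, the field
\[
\psi_L(t,f)=L^{-\frac{d+2}2}e^{-i\omega L^2t}\sum_xf(x/L)Z_{L^2t}(x),\qquad t\in\R,\ f\in C_c^\infty(\R^d),
\]
converges in finite dimensional distributions to the centred stationary solution of
\begin{equation}\label{eq:SHE}
\partial_t\psi=\alpha\Delta\psi+\sqrt\epsilon\,\Sigma\,\dot W,
\end{equation}
namely $\psi_t=\sqrt\epsilon\,\Sigma\int_{-\infty}^te^{(t-r)\alpha\Delta}\de W_r$. Here $\dot W$ is a standard rotation invariant complex space-time white noise.

\emph{(iii) Bifurcation.} Take $a\in\R$, $\mu=\mu_c+aL^{-2}$ and arbitrary deterministic initial conditions, possibly depending on $L$. Every sequence $L\to\infty$ has a subsequence along which
\[
\phi_L(t,x)=Le^{-i\omega L^2t}\,\E Z_{L^2t}(\lfloor Lx\rfloor)
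\]
converges, locally uniformly on $(0,\infty)\times\R^d$, to a solution of
\begin{equation}\label{eq:CGL}
\partial_t\phi=\alpha\Delta\phi+a\gamma\phi-c|\phi|^2\phi.
\end{equation}
Without the expectation, the convergence holds in $L^2$ for each $t>0$ after integration against a test function. There is a constant initial condition $X^*$ for which
\begin{equation}\label{eq:amplitude}
|\phi_L(t,x)|^2\to\frac{a\Re\gamma}{\Re c\,\big(1-e^{-2at\Re\gamma}\big)},
\end{equation}
where the right hand side is $1/(2t\Re c)$ if $a=0$.
\end{theorem}

By \eqref{eq:amplitude} the power $t^{-1/2}$ in (i) is sharp. For $a>0$ the same formula describes a collective oscillation with amplitude proportional to $\sqrt{\mu-\mu_c}$, lasting for any multiple of the time $(\mu-\mu_c)^{-1}$. It is not proved here that this oscillation lasts forever at fixed $\mu>\mu_c$. The dimensions $d\leq4$ and the case of larger shear are also not covered.

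\section{Normal form and induction over scales}\label{sec:normal}

Rescaling $\mu$, assume $|\gamma_0|=1/10$. Fix
\[
\kappa=\tfrac1{100},\qquad(\eta_1,\eta_2,\eta_3,\eta_4)=(\eta,4\eta,7\eta,N_0\eta),\qquad p=12d/\eta.
\]
Here $N_0$ is a large absolute constant, chosen in section \ref{sec:propagation}, and $\eta$ is then taken small enough.

\subsection{Derivatives of the flow}
A \emph{datum} is a pair $\xi=(X,\mu)$. Let $X_t(\xi,x)$ be the corresponding solution, and set
\[
\xi_t=(X_t(\xi),\mu),\qquad u_t(\xi,x)=\E\,\Pi X_t(\xi,x).
\]
By the Markov property $u_{t+s}(\xi)=\E u_s(\xi_t)$. Write $\partial_y$ for the derivative with respect to the initial value at $y$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem:apriori}
Let $q\geq2$ and $j+l\geq1$. Uniformly in $X\in\XX$, bounded $\mu$ and $\epsilon\leq1$,
\[
\|X_t(x)\|_q\leq C(1+t^{-1/2}),\qquad\|\partial_\mu^l\partial_{y_1}\cdots\partial_{y_j}X_t(x)\|_q\leq Ce^{Ct-2\sum_i|y_i-x|}.
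\]
On bounded time intervals, the difference between $X_t$ and the solution without noise obeys the same bounds with a prefactor that vanishes as $\epsilon\downarrow0$.
\end{lemma}

For a direction $e=(v,\nu)$ in the space of data set $|e|_t=\max(\|v\|_\infty,t^{1/2}|\nu|)$. Call $e$ a \emph{$t$-direction} if $|e|_t\leq t^{-1/2}$. The symbol $\partial^j$ denotes a mixed derivative in $j$ such directions, $1\leq j\leq4$. A bound containing the weight $g_t(x)$ stands for two bounds:
\begin{itemize}
\item the \emph{uniform case}, with arbitrary directions and $g_t=1$;
\item the \emph{point case}, where the first direction has $\nu=0$ and is supported at a single site $y$, and $g_t(x)=G_t(x-y)$.
\end{itemize}
Two rules are used repeatedly, for times of order at most $T$.

\emph{Composition.} Suppose that a derivative of the flow at $x$ is evaluated at a random datum and in random directions $V_i$, all independent of the flow. By Lemma \ref{lem:apriori} the directions can be cut off at distance $T^2$ from $x$. The error is of relative size $e^{-T^2/2}$ and is not displayed. A maximum over the remaining sites costs a factor $T^{3d/q}$ in $L^q$. Conditioning and H\"older's inequality then show that an $L^q$ bound in terms of the norms $\|v_i\|_\infty$ remains true with $\sup_x\|V_i(x)\|_{q_i}$ in their place, where $\sum_i1/q_i=1/q\leq4/p$, at the cost of a factor $T^\eta$. If a kernel bound is available for $V_1$, no maximum is needed for it: the kernel is convolved with $\|V_1(\cdot)\|_{q_1}$. In the chain rule the orders of the inner derivatives add up to $j$, so bounds on $\partial^j$ in $L^{p/j}$ compose \emph{without loss of integrability}. The rule applies equally to $u_t$ and to the nearest neighbour flow $\cS_t$ below.

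\emph{Interpolation.} Let $I$ be an interval of length of order $1/T$. If a function on $\XX\times I$ is bounded by $a$, and its $k$-th derivatives in $T$-directions are bounded by $a'\geq a$, then its $j$-th derivatives, $j<k$, are bounded by $Ca^{1-j/k}(a')^{j/k}$. This is the Landau--Kolmogorov inequality on segments, followed by polarization.

\subsection{The normal form}
Given $(\hat\mu,\omega,\alpha,c,\gamma)$, let $\cS_t(z,\mu)$ be the flow on bounded fields $z:\Zd\to\CC$ of
\begin{equation}\label{eq:latticeCGL}
\dot z=i\omega z+\alpha\Delta z+\gamma(\mu-\hat\mu)z-c|z|^2z.
\end{equation}

\begin{lemma}\label{lem:CGL}
There is $C_1=C_1(d,c_0)$ such that, for every $R\geq1$ and $\theta\in(0,1]$, there are $\vartheta,C>0$ with the following property. Suppose that $(\alpha,c,\gamma)$ is within $\vartheta$ of $(1,c_0,\gamma_0)$. Let $T\geq1$, $h=T^{-1/2}$, $\|z\|_\infty\leq Rh$, $|\mu-\hat\mu|\leq h^2$ and $t\leq T$.

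\emph{(a)} For $k\leq4$ and $T$-directions,
\[
\|\nabla^k\cS_t\|_\infty\leq Ch(1+t)^{-k/2},\qquad|\partial^j\cS_t(x)|\leq Ch\,g_t(x).
\]
Moreover $\cS_t/h$ is $C$-Lipschitz in $(T\hat\mu,T\omega,\alpha,c,\gamma)$.

\emph{(b)} If $t\geq\max(1,T/200)$, then $\|\cS_t\|_\infty\leq C_1t^{-1/2}$ and
\[
|\partial_y\cS_t(x)|\leq e^{t(\mu-\hat\mu)\Re\gamma}e^{t\Delta}(x-y)+\theta G_t(x-y)\leq C_1G_t(x-y).
\]
\end{lemma}

It is essential that $C_1$ does not depend on $R$. This is the only use of the bound on the shear.

\subsection{The induction hypothesis}
Large constants $K_1,\Lambda,K_0,T_*$ are chosen in this order, with $\Lambda\geq256$. Lemma \ref{lem:CGL} is used with $R=16K_1\sqrt\Lambda$ and with $\theta$ so small that
\begin{equation}\label{eq:theta}
e^{-\Re\gamma_0/512}+\theta\sup_t\sum_xG_t(x)<1.
\end{equation}
A set of parameters $(\hat\mu,\omega,\alpha,c,\gamma,\zeta,K)$ is \emph{admissible} if it is within a sufficiently small distance $\vartheta$ of the \emph{bare} set $(0,\omega_0,1,c_0,\gamma_0,\mathrm{id},\|\iota\|)$. Put $z_t=\zeta(u_t)$. The constant configuration $X^*$ is fixed in the Appendix.

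Property $\bP(T)$ holds, with given admissible parameters, if the following bounds are true for all $\xi,\xi'\in\XX\times I$, where $I=[\hat\mu-1/T,\hat\mu+1/T]$. For $1\leq t\leq T$ and $t$-directions,
\begin{align}
\|X_t(\xi,x)-X_t(\xi',x)\|_p&\leq K_0t^{-1/2},\tag{P0}\label{P0}\\
\|\partial^jX_t(\xi,x)\|_{p/j}&\leq K_0t^{-1/2+\eta_j}g_t(x),\tag{P1}\label{P1}\\
\|X_t(\xi,x)-X_t(\xi',x)\|_p&\leq K|u_t(\xi,x)-u_t(\xi',x)|+K_0t^{-8\kappa}|\xi-\xi'|_t.\tag{P2}\label{P2}
\end{align}
For $T/\Lambda\leq s\leq t\leq T$,
\begin{gather}
\|z_t(\xi)\|_\infty\leq K_1t^{-1/2},\qquad|z_t(X^*,\mu)|\geq K_1^{-1}t^{-1/2},\tag{P3}\label{P3}\\
\|z_t(\xi)-\cS_{t-s}(z_s(\xi),\mu)\|_\infty\leq T^{-1/2-\kappa}.\tag{P4}\label{P4}
\end{gather}
Inequality \eqref{P2} plays the role of a centre manifold. It says that, for given noise, the solution depends on the datum essentially through its mean amplitude.

\begin{proposition}\label{prop:start}
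For every $T\geq T_*$ there is $\epsilon_0(T)>0$ such that $\bP(T)$ holds with the bare parameters when $\epsilon\leq\epsilon_0(T)$.
\end{proposition}

\begin{theorem}\label{teo:step}
Let $T\geq T_*$ and $\epsilon\leq1$. Suppose that $\bP(T)$ holds with parameters within $\vartheta/2$ of the bare ones. Then $\bP(64T)$ holds with new parameters such that $\zeta'\circ\zeta^{-1}(z)=z+\beta\bar z+\beta_0$ and
\begin{equation}\label{eq:increments}
\begin{gathered}
T|\hat\mu'-\hat\mu|+T|\omega'-\omega|+|\alpha'-\alpha|+|c'-c|+|\gamma'-\gamma|\leq T^{-\kappa/5},\\
|\beta|+T^{1/2}|\beta_0|+|K'-K|\leq T^{-\kappa/5}.
\end{gathered}
\end{equation}
\end{theorem}

The proof of Proposition \ref{prop:start} is postponed to the Appendix. Theorem \ref{teo:step}, in which the noise need not be small, is proved in the next three sections.

\section{Reduction principle}\label{sec:reduction}

Until the end of section \ref{sec:propagation}, assume $\bP(T)$ and $\mu\in I$, and set
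\[
h=T^{-1/2},\quad\varrho=T^{-2\kappa},\quad\tau=\varrho^2T,\quad\ell=T^\eta\sqrt\tau,\quad t_0=T/\Lambda,\quad s_0=1/\omega_0.
\]
Write $a\lesssim a'$, or $a=\cO(a')$, if $|a|\leq CT^{N\eta}a'$. Here $N$ is an absolute constant, and $C$ may depend on $K_0,K_1,\Lambda,\eta$ but not on $T$. Since $\eta$ is small and $T_*$ is large, every fixed negative power of $T$ that occurs below absorbs this factor. Bounds on fields are uniform in $x$.

Splitting $[0,t]$ into at most $128$ equal parts and composing \eqref{P1} gives, for $1\leq t\leq66T$ and $t$-directions,
\begin{equation}\label{eq:crude}
\|\partial^jX_t(x)\|_{p/j}\lesssim t^{-1/2}g_t(x).
\end{equation}
In $T$-directions the bound is therefore $hg_t(x)$, and by Lemma \ref{lem:apriori} this holds for $t\leq1$ too. For $t\geq T$, the use of $128$ parts improves the exponential rate in the point case:
\begin{equation}\label{eq:tail}
\|\partial^jX_t(x)\|_{p/j}\lesssim hT^{-d/2}e^{-2|x-y|/\sqrt t}.
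\end{equation}
By the Markov property, \eqref{P0} and \eqref{P3} give
\begin{equation}\label{eq:close}
\|X_t(\xi,x)-X_t(\xi',x)\|_p\leq Ch\quad(t\geq t_0/2),\qquad\|z_t\|_\infty\leq K_1t_0^{-1/2}\quad(t\geq t_0).
\end{equation}

Call a field $\tilde z$ \emph{regular} if $\|\nabla^k\tilde z\|_\infty\lesssim h^{1+k}$ for $0\leq k\leq4$. This section proves two theorems.

\begin{theorem}\label{teo:closed}
There are deterministic maps $M_s(z,\mu)$, $0\leq s\leq T$, which commute with the symmetries of the lattice and obey the derivative bounds \eqref{eq:crude} of $X_s$, such that
\[
z_{t+s}(\xi)=M_s(z_t(\xi),\mu)+\cO(h\varrho^3),\qquad t_0\leq t\leq65T.
\]
\end{theorem}

\begin{theorem}\label{teo:regular}
For $25t_0\leq t\leq65T$, the field $z_t(\xi)$ is within $\cO(h\varrho^3)$ of a regular field.
\end{theorem}

The error $h\varrho^3$ is much smaller than the one in \eqref{P4}. The gain comes from \eqref{P2} and from the next lemma, which is where $d\geq5$ enters.

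\begin{lemma}\label{lem:mart}
Let $t\leq66T$, $t'\geq1$ and $0\leq s\leq t-t'$. Put $\cM=u_{t'}(\xi_{t-t'},x)-u_{t-s}(\xi_s,x)$. Then, for $j\leq3$ and $T$-directions,
\[
\|\cM\|_p+\|\partial^j\cM\|_{p/j}\lesssim(t')^{-3/4}.
\]
In the point case with $s\geq t_0$, the bound on $\partial^j\cM$ has a further factor $T^{-d/2}$.
\end{lemma}
\begin{proof}
Ito's formula for the martingale $r\mapsto u_{t-r}(\xi_r,x)$ gives
\begin{equation}\label{eq:Clark}
\cM=\sqrt\epsilon\int_s^{t-t'}\sum_{x'}\partial_{x'}u_{t-r}(\xi_r,x)\,\sigma(X_r(x'))\,\de B_r(x').
\end{equation}
Differentiating the integrand $j$ times produces derivatives of $u_{t-r}$ of order at most $4$, always with one direction supported at $x'$. By \eqref{eq:crude} and composition the result is $\cO(G_{t-r}(x-x'))$ in $L^{p/j}$. In the point case, the factor containing the first direction contributes $\|G_r\|_\infty\leq CT^{-d/2}$. The Burkholder--Davis--Gundy and Minkowski inequalities conclude, since
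\[
\int_{t'}^\infty\sum_xG_r(x)^2\,\de r\leq C(t')^{1-d/2}\leq C(t')^{-3/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{teo:closed}}

\textit{STEP 1: a random chart.} Let $Y^0,Y^1,Y^2$ solve \eqref{eq:SDE} with parameter $\hat\mu$ and the same noise, starting from $X^*$ at times $0,-s_0,-2s_0$. Their mean amplitudes at time $t_0$ are the constants $z_{t_0+ks_0}(X^*,\hat\mu)$, $k=0,1,2$. By \eqref{P3} and \eqref{P4} they equal $e^{ik\omega s_0}z_*+o(h)$, with $|z_*|$ of order $h$. Since $\omega s_0$ is close to $1$, they form a non-degenerate triangle of size $h$. Let $\lambda_k(z)$ be the barycentric coordinates for this triangle, and define
\[
\Psi(z)(x)=\sum_k\lambda_k(z(x))\,Y^k_{t_0}(x),\qquad M_s(z,\mu)=\E z_s(\Psi(z),\mu).
\]
The map $\Psi$ is affine at each site, and its slope is bounded in $L^p$ by \eqref{eq:close}. The law of $(Y^0,Y^1,Y^2)$ has the symmetries of the lattice. So $M_s$ has the stated bounds and symmetries.

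\textit{STEP 2: every solution is close to the chart.} It is claimed that
\begin{equation}\label{eq:chart}
\|X_{t_0}(\xi,x)-\Psi(z_{t_0}(\xi))(x)\|_{p/2}\lesssim h\varrho^3.
\end{equation}
Fix $x$ and freeze the bounded numbers $\lambda_k=\lambda_k(z_{t_0}(\xi,x))$. The field $U_r=X_r-\sum_k\lambda_kY_r^k$ then satisfies $\E\,\Pi U_{t_0}(x)=0$. Put $t'=T^{4/5}$ and $r=t_0-t'$. At time $r$ the four solutions differ by $O(h)$ in $L^p$, and their parameters differ by at most $h^2$. Expand the flow on $[r,t_0]$ to first order around $\xi^0=(Y^0_r,\hat\mu)$. As $\sum_k\lambda_k=1$, the constant terms cancel, and in $L^{p/2}$
\begin{align*}
U_{t_0}(x)&=\D X_{t'}(\xi^0)[U_r](x)+\cO(\sqrt{t'}\,h^2),\\
\E[\Pi U_{t_0}(x)\mid\mathcal F_r]&=\D u_{t'}(\xi^0)[U_r](x)+\cO(\sqrt{t'}\,h^2).
\end{align*}
By Lemma \ref{lem:mart}, applied to each of the four solutions, the conditional expectation is $\cO((t')^{-3/4})$. Letting $\xi'\to\xi$ in \eqref{P2} gives
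\begin{equation}\label{eq:P2d}
\|\D X_t(\xi)[e](x)\|_p\leq K|\D u_t(\xi)[e](x)|+K_0t^{-8\kappa}|e|_t.
\end{equation}
Applied at time $t'$, this yields
\[
\|U_{t_0}(x)\|_{p/2}\lesssim\sqrt{t'}\,h^2+(t')^{-3/4}+(t')^{-8\kappa}h=h\big(2T^{-1/10}+T^{-32\kappa/5}\big).
\]
Since $\varrho^3=T^{-6\kappa}$, \eqref{eq:chart} follows.

\textit{STEP 3.} Insert \eqref{eq:chart} in $z_{t_0+s}(\xi)=\E z_s(\xi_{t_0})$ and use the kernel bound on $\D z_s$. This proves the theorem for $t=t_0$. Applying that case to the datum $\xi_{t-t_0}$ and taking expectations,
\[
z_{t+s}(\xi)=\E M_s(z_{t_0}(\xi_{t-t_0}),\mu)+\cO(h\varrho^3).
\]
Finally $z_{t_0}(\xi_{t-t_0})=z_t(\xi)+\cO(T^{-3/4})$ in $L^p$, by Lemma \ref{lem:mart}.\qed

\subsection{Proof of Theorem \ref{teo:regular}}
Observe first that a translation invariant map $F$ preserves regular fields if $F$ and its first four derivatives in $T$-directions are $\cO(h)$. Indeed, with $\tilde z_\lambda=\prod_{i\leq k}(1+\lambda_i\nabla_i)\tilde z$,
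\begin{equation}\label{eq:preserve}
\nabla_1\cdots\nabla_kF(\tilde z)=\int_{[0,1]^k}\partial_{\lambda_1}\cdots\partial_{\lambda_k}F(\tilde z_\lambda)\,\de\lambda=\cO(h^{1+k}).
\end{equation}
Write $M_{2t_0}=M'+M''$, where $M'(z)=\E\,\cS_{t_0}(z_{t_0}(\Psi(z),\mu),\mu)$. Every value of $M'$ is regular, by Lemma \ref{lem:CGL}(a). By \eqref{P4}, $\|M''\|_\infty\leq hT^{-\kappa}$. The derivatives of $M''$ are $\cO(h)$, so by interpolation its Lipschitz constant is $\cO(T^{-\kappa/2})$.

Suppose that $z_t=\tilde z+\cO(hT^{-k\kappa/2})$ with $\tilde z$ regular and $k<12$. Then $M'(z_t)+M''(\tilde z)$ is regular, and by Theorem \ref{teo:closed} it differs from $z_{t+2t_0}$ by $\cO(hT^{-(k+1)\kappa/2})$. Starting from $\tilde z=0$ and $k=0$, twelve steps give the result.\qed

\section{The amplitude equation}\label{sec:amplitude}

In this section the closed equation is identified with a normal form. Set $\Delta_\tau=(e^{\tau\Delta}-1)/\tau$. If $\tilde z$ is the regular approximation of $z_t$, then
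\begin{equation}\label{eq:Dtau}
\Delta_\tau z_t=\Delta\tilde z+\cO(h^3\varrho)=\cO(h^3).
\end{equation}
Give weight $1$ to $z,\bar z$ and weight $2$ to $\mu-\hat\mu$. The first lemma says that the fields $z_t(\xi)$ are varied enough to determine coefficients.

\begin{lemma}\label{lem:rich}
Let $P(z,\mu)$ be a polynomial of weight at most $3$, and let $Q(q)$ be either $Q_0q$ or $Q_0\bar q$. Suppose that
\[
|P(z_t(\xi,x),\mu)+Q(\Delta_\tau z_t(\xi,x))|\leq\delta
\]
for all $\xi\in\XX\times I$, $x\in\Zd$ and $t\in[T/4,T/2]$. Then the coefficients of weight $k$ of $P$ are $\cO(\delta h^{-k})$, and $Q_0=\cO(\delta h^{-3})$.
\end{lemma}
\begin{proof}
Take $X=X^*$, so that $\Delta_\tau z_t=0$, and $\mu=\hat\mu$ or $\mu=\hat\mu-1/T$. By \eqref{P3} and \eqref{P4}, $z_t$ is within $o(h)$ of a spatially constant solution of \eqref{eq:latticeCGL}. This solution has angular velocity $\omega+O(h^2)$, and its modulus is of order $h$ and decreases by a fixed factor. So the values of $z_t/h$ are $o(1)$-dense in an annulus of fixed width. As $P$ is affine in $\mu$, equivalence of norms on polynomials gives the claim for $P$.

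It remains to find a datum with $h^3\lesssim\|\Delta_\tau z_t\|_\infty$. Take $t=T/4$, $\mu=\hat\mu$ and $z_*=z_t(X^*)$. Let $X'$ equal $X_{s_0}(X^*)$ on the ball of radius $T^{1/2+\eta}$ and $X^*$ outside, and put $f=\E z_t(X')$. By the kernel bound,
\[
f(0)=e^{i\omega s_0}z_*+o(h),\qquad f(x)=z_*+o(h)\quad\text{for }|x|\geq2T^{1/2+\eta}.
\]
If $s$ is a multiple of $\tau$ of order $T^{1+3\eta}$, then $(e^{s\Delta}f)(0)=z_*+o(h)$. Hence
\[
h/C\leq|f(0)-(e^{s\Delta}f)(0)|\leq s\|\Delta_\tau f\|_\infty,
\]
and some realization of $X'$ has the required property.
\end{proof}

\begin{theorem}\label{teo:amplitude}
There are parameters $(\hat\mu',\omega',\alpha',c',\gamma',\zeta')$, whose increments as measured in \eqref{eq:increments} are $\cO(T^{-\kappa/4})$, such that $z'_t=\zeta'(u_t)$ satisfies
\[
z'_t(\xi)=\cS'_{t-s}(z'_s(\xi),\mu)+\cO(h\varrho)
\]
for $32t_0\leq s\leq t\leq64T$ and $\mu\in I'=\{|\mu-\hat\mu'|\leq1/(64T)\}$.
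\end{theorem}

\begin{proof}
Throughout, $32t_0\leq t\leq65T$.

\textit{STEP 1: Taylor expansion.} Let $s\leq2\tau$ and fix $x$. In Theorem \ref{teo:closed} replace $z_t$ by its regular approximation $\tilde z$. By the kernel bound, $\tilde z$ can be set to zero at distance greater than $\ell$ from $x$. Inside this ball write
\[
\tilde z=f_1+f_2+f_3+\cO(h\varrho^3),
\]
where $f_1,f_2,f_3$ are the constant, linear and quadratic Taylor terms at $x$, formed with central differences. Measured in $\tau$-directions, $f_k$ has size $\cO(\varrho^k)$ and $\mu-\hat\mu$ has size at most $\varrho^2$. The derivatives of $M_s$ in $\tau$-directions are $\cO(h/\varrho)$.

Expand $M_s$ to third order at $(0,\hat\mu)$, and discard the products of size $\varrho^4$. The terms linear in $f_2$ vanish by reflection symmetry. By cubic symmetry, $f_3$ enters only through $\Delta\tilde z(x)$. With \eqref{eq:Dtau} this gives
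\begin{equation}\label{eq:Taylor}
z_{t+s}=P_s(z_t,\mu)+Q_s(\Delta_\tau z_t)+\cO(h\varrho^3).
\end{equation}
Here $P_s$ has weight at most $3$, and its coefficients of weight $k\geq1$ are $\cO(\tau^{(k-1)/2})$. The map $Q_s$ is real-linear, of norm $\cO(\tau)$. Neither depends on $t$, $x$ or $X$.

\textit{STEP 2: the new coordinate.} The time $s_0$ is bounded, so $M_{s_0}$ has bounded derivatives with exponentially decaying kernels. Hence $z_{t+s_0}=\mathsf A(z_t)+\cO(h\varrho^3)$ for a real-affine map $\mathsf A$ of $\CC$. By \eqref{P4} and regularity, also $z_{t+s_0}=e^{i\omega s_0}z_t+\cO(hT^{-\kappa})$ for $t\leq T/2$. By Lemma \ref{lem:rich}, $\mathsf A(0)=\cO(hT^{-\kappa})$, and the linear part of $\mathsf A$ is within $\cO(T^{-\kappa})$ of the rotation by $\omega s_0$.

This rotation has simple eigenvalues different from $1$. Centring at the fixed point of $\mathsf A$ and taking a left eigenvector produces $z'=z+\beta\bar z+\beta_0$, with $|\beta|+|\beta_0|/h\lesssim T^{-\kappa}$, such that
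\begin{equation}\label{eq:rotation}
z'_{t+s_0}=\mathsf m\,z'_t+\cO(h\varrho^3),\qquad\mathsf m=e^{i\omega s_0}+\cO(T^{-\kappa}).
\end{equation}
This defines $\zeta'$. For the rest of the proof the prime on $z$ is omitted. Formula \eqref{eq:Taylor} and Lemma \ref{lem:rich} remain valid, and so does \eqref{P4} with error $\cO(hT^{-\kappa})$.

\textit{STEP 3: removal of the non-resonant terms.} Compute $z_{t+s+s_0}$ by applying \eqref{eq:Taylor} and \eqref{eq:rotation} in both orders. With $z=z_t(x)$ and $q=\Delta_\tau z_t(x)$,
\[
P_s(\mathsf mz,\mu)-\mathsf mP_s(z,\mu)+Q_s(\mathsf mq)-\mathsf mQ_s(q)=\cO(h\varrho^3).
\]
Here the coefficient of $z^k\bar z^l$ is multiplied by $\mathsf m^k\bar{\mathsf m}^l-\mathsf m$. As $\mathsf m$ is close to $e^i$ and $k+l\leq3$, this factor is bounded away from zero unless $k-l=1$. Likewise the term in $q$ cancels, and the term in $\bar q$ is multiplied by $\bar{\mathsf m}-\mathsf m$. By Lemma \ref{lem:rich}, all the non-resonant terms of \eqref{eq:Taylor} can be moved into the error. Thus, for $s\leq2\tau$,
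\begin{equation}\label{eq:onestep}
\begin{gathered}
e^{-i\omega s}z_{t+s}=z_t+\tau F_s(z_t)+\cO(h\varrho^3),\\
F_s(z)=a_sz+\alpha_s\Delta_\tau z+\gamma_s(\mu-\hat\mu)z-c_s|z|^2z,
\end{gathered}
\end{equation}
with complex coefficients and $\alpha_s,\gamma_s,c_s=\cO(1)$.

\textit{STEP 4: comparison with the old coefficients.} Let $F$ be the same expression with coefficients $(0,\alpha,\gamma,c)$. By \eqref{eq:preserve} the flow $\cS_s$ preserves regular fields, so the second time derivative of $e^{-i\omega s}\cS_s(\tilde z)$ is $\cO(h^5)$. Therefore, for $s\leq T$,
\begin{equation}\label{eq:consistency}
e^{-i\omega s}\cS_s(z_t,\mu)=z_t+sF(z_t)+\cO(h\varrho^3+sh^3\varrho+s^2h^5).
\end{equation}
Take $t\in[T/4,T/2]$, $N=\lfloor T^{1-\kappa/2}/\tau\rfloor$ and $v_k=e^{-i\omega k\tau}z_{t+k\tau}$. By \eqref{P4} and \eqref{eq:consistency}, for $k\leq N$,
\[
v_k-v_0=k\tau F(v_0)+\cO(hT^{-\kappa})=\cO(hT^{-\kappa/2}).
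\]
Sum \eqref{eq:onestep} with $s=\tau$ over $N$ steps and divide by $N\tau$:
\begin{equation}\label{eq:average}
\frac1N\sum_{k<N}F_\tau(v_k)=F(v_0)+\cO(h^3T^{-\kappa/2}).
\end{equation}
For the datum $X^*$ this gives $a_\tau=\cO(h^2)$.

For any datum, $v_k-v_0$ is within $\cO(h\varrho^3)$ of a regular field. The inequality $\|\Delta f\|_\infty^2\leq4\|f\|_\infty\|\Delta^2f\|_\infty$ then gives $\Delta_\tau(v_k-v_0)=\cO(h^3T^{-\kappa/4})$. So \eqref{eq:average} implies $F_\tau(z_t)-F(z_t)=\cO(h^3T^{-\kappa/4})$, and by Lemma \ref{lem:rich}
\[
T|a_\tau|+|\alpha_\tau-\alpha|+|\gamma_\tau-\gamma|+|c_\tau-c|\lesssim T^{-\kappa/4}.
\]
Set $(\alpha',\gamma',c')=(\alpha_\tau,\gamma_\tau,c_\tau)$. Since $\Re\gamma'$ is bounded below, the equation
\[
i\omega'-\gamma'\hat\mu'=i\omega-\gamma'\hat\mu+a_\tau
\]
has a unique real solution $(\omega',\hat\mu')$, with the stated increments. In particular $I'\subset I$.

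\textit{STEP 5: iteration.} Let $\mu\in I'$. Formula \eqref{eq:consistency} holds for $\cS'$ with $F_\tau$ in place of $F$. Hence $z_{t+\tau}=\cS'_\tau(z_t,\mu)+\cO(h\varrho^3)$. There are at most $64\varrho^{-2}$ steps, and $\cS'_s$ is $C$-Lipschitz for $s\leq64T$. A telescoping sum proves the theorem when the time difference is a multiple of $\tau$.

For the remaining times, \eqref{eq:onestep} gives
\begin{equation}\label{eq:short}
z_{t+s}=e^{i\omega s}(1+\delta_s)z_t+\cO(h\varrho^2),\qquad\delta_s=\tau a_s.
\end{equation}
Testing on $X^*$ shows that $\delta_s=o(1)$, by \eqref{P4}, and that
\[
(1+\delta_s)(1+\delta_{s'})=1+\delta_{s+s'}+\cO(\varrho^2),\qquad s,s'\leq\tau.
\]
As $\delta_\tau=\cO(\varrho^2)$, one has $\delta_{s+\tau}=\delta_s+\cO(\varrho^2)$. Taking $s'=s$ then gives $\frac32\sup_{s\leq\tau}|\delta_s|\leq\sup_{s\leq\tau}|\delta_s|+\cO(\varrho^2)$, so $\delta_s=\cO(\varrho^2)$. Therefore $z_{t+s}=\cS'_s(z_t,\mu)+\cO(h\varrho^2)$ for all $s\leq\tau$.
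\end{proof}

\section{Proof of Theorem \ref{teo:step}}\label{sec:propagation}

Let $\mu\in I'$. Since $I'\subset I$, and $K'$ will be at least $K$, the bounds \eqref{P0}--\eqref{P2} have to be proved only for $T<t\leq64T$.

\textit{STEP 1: \eqref{P4}, \eqref{P3} and \eqref{P0}.} Theorem \ref{teo:amplitude} gives \eqref{P4}, because $\varrho=T^{-2\kappa}$. On $[32t_0,64t_0]$ the bounds \eqref{P3} hold for $z'$ up to a factor $1+o(1)$. They are extended from $t/2$ to $t$ by Theorem \ref{teo:amplitude}, as follows. Lemma \ref{lem:CGL}(b) gives $\|z'_t\|_\infty\leq2C_1t^{-1/2}$. For the datum $X^*$, solving the spatially constant equation gives
\[
|z'_t|^{-2}\leq(1+o(1))\,e^{1/5}\big(|z'_{t/2}|^{-2}+t\Re c'\big).
\]
As $e^{1/5}<2$, both bounds are reproduced if $K_1$ is large in terms of $d$ and $c_0$.

Next apply \eqref{P2} on $[t-T/2,t]$ and use \eqref{eq:close}. The left hand side of \eqref{P0} is at most $CKK_1t^{-1/2}+\cO(hT^{-8\kappa})$, with $C$ absolute. This suffices if $K_0$ is large.

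\textit{STEP 2: \eqref{P2}.} Write $[f]=f(\xi)-f(\xi')$ and $\Theta=|\xi-\xi'|_T$. By \eqref{eq:crude}, $\|[X_r(x)]\|_p\lesssim\Theta$ for all $r\leq64T$. Apply \eqref{P2} on $[t-\tau,t]$. By the kernel bound, the difference at time $t-\tau$ can first be cut off at distance $\ell$ from $x$. Lemma \ref{lem:mart}, integrated along the segment from $\xi$ to $\xi'$, replaces $[u_\tau(\xi_{t-\tau},x)]$ by $[u_t(x)]$ with an $L^p$ error $\cO(\tau^{-3/4}h^{-1}\Theta)$. The result is
\begin{equation}\label{eq:once}
\begin{aligned}
\|[X_t(x)]\|_p\leq{}&K|[u_t(x)]|+\cO(T^{-1/5}\Theta)\\
&+\cO(\tau^{-8\kappa})\Big(\max_{|y-x|\leq\ell}\|[X_{t-\tau}(y)]\|_p+\varrho\Theta\Big).
\end{aligned}
\end{equation}
The same inequality at $(t-\tau,y)$ gives
\[
\|[X_{t-\tau}(y)]\|_p\leq K|[u_{t-\tau}(y)]|+\cO(\tau^{-8\kappa}\Theta).
\]
By Theorem \ref{teo:regular} and \eqref{eq:short}, the function $z'_t(x)-e^{i\omega\tau}z'_{t-\tau}(y)$ of the datum is $\cO(h\varrho)$ when $|y-x|\leq\ell$. By interpolation its derivative is $\cO(h\varrho^{1/2})$. Hence
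\[
|[u_{t-\tau}(y)]|\leq C|[u_t(x)]|+\cO(T^{-\kappa}\Theta).
\]
Substituting in \eqref{eq:once},
\[
\|[X_t(x)]\|_p\leq\big(K+\cO(\tau^{-8\kappa})\big)|[u_t(x)]|+\cO(\tau^{-8\kappa}T^{-\kappa}\Theta).
\]
Now $\tau^{-8\kappa}T^{-\kappa}=T^{-9\kappa+32\kappa^2}\leq T^{-8\kappa-\kappa/2}$. So \eqref{P2} holds with $K'=K+T^{-\kappa}$.

\textit{STEP 3: \eqref{P1} for $j\leq3$.} Let $\bar g=1$ in the uniform case and $\bar g=T^{-d/2}$ in the point case. Apply the chain rule at time $t-\tau$, both to $X_t(x)$ and to $u_\tau(\xi_{t-\tau},x)$. The inner derivatives have size $\cO(\varrho)$ when measured in $\tau$-directions. So the terms with an outer derivative of order at least $2$ are $\cO(h\varrho\bar g)$. The terms with an outer derivative of order $1$ are compared by \eqref{eq:P2d}. Using also Lemma \ref{lem:mart} with $s=64t_0$,
\begin{equation}\label{eq:toMean}
\|\partial^jX_t(x)\|_{p/j}\leq K\big\|\partial^j\{u_{t-s}(\xi_s,x)\}\big\|_{p/j}+\cO(h\varrho\bar g).
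\end{equation}
By Theorem \ref{teo:amplitude}, the function $\cE=z'_{t-s}-\cS'_{t-2s}(z'_s,\mu)$ of the datum is $\cO(h\varrho)$. Its fourth derivatives are $\cO(h)$, so its first three are $\cO(h\varrho^{1/4})$. With
\[
Y=z'_s(\xi_s)=\E[\zeta'(\Pi X_{2s})\mid\mathcal F_s],
\]
inequality \eqref{eq:toMean} becomes
\begin{equation}\label{eq:toS}
\|\partial^jX_t(x)\|_{p/j}\leq2K\big\|\partial^j\{\cS'_{t-2s}(Y,\mu)(x)\}\big\|_{p/j}+\cO(h\varrho^{1/4}\bar g).
\end{equation}
Conditional expectation is a contraction, and $2s\leq T$. So \eqref{P1} at time $2s$ gives, in $t$-directions,
\[
\|\partial^jY(x)\|_{p/j}\leq2\|\Pi\|K_0(2s/t)^{\eta}\,t^{-1/2+\eta_j}g_{2s}(x).
\]
The term $\D\cS'[\partial^jY]$ of the chain rule is bounded with the deterministic kernel of Lemma \ref{lem:CGL}(b). By Lemma \ref{lem:CGL}(a), composition and the values of $\eta_1,\eta_2,\eta_3$, all the other terms are at most $ChT^{\eta_j-\eta}g_t(x)$. The first term on the right of \eqref{eq:toS} is therefore at most
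\begin{equation}\label{eq:contraction}
\big(C_2\Lambda^{-\eta}+o(1)\big)K_0t^{-1/2+\eta_j}g_t(x),
\end{equation}
where $C_2$ does not depend on $\Lambda$ or $K_0$. Choose $\Lambda$ with $C_2\Lambda^{-\eta}\leq1/2$. This proves \eqref{P1} in the uniform case.

In the point case, the error in \eqref{eq:toS} can be replaced by its minimum with \eqref{eq:tail}, hence by the geometric mean of the two. This is $\cO(h\varrho^{1/8}G_t(x-y))$, and \eqref{P1} follows again.

\textit{STEP 4: \eqref{P1} for $j=4$.} Divide $[0,t]$ into $N\geq64$ equal blocks, with $N$ a small power of $T$. By the chain rule, $\partial^4X_t$ is a sum over the blocks of source terms, each transported to time $t$ by the first derivative of the flow. A source term contains a derivative of order $2$, $3$ or $4$ of the flow on its block.

In the sources of order $4$ the arguments are four first derivatives, and each gains a factor $N^{-1/2}$ when measured in $(t/N)$-directions. The remaining sources involve only derivatives of order at most $3$. Thus
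\[
\|\partial^4X_t(x)\|_{p/4}\leq CT^{N_1\eta}\Big(N\cdot(t/N)^{-1/2+\eta_4}N^{-2}+N\cdot(t/N)^{-1/2}N^{-1}\Big)g_t(x),
\]
where $N_1$ is an absolute constant that does not depend on $N_0$. The bracket is at most $t^{-1/2}(t^{\eta_4}N^{-1/2}+N^{1/2})$. Take $N=\lceil T^{(2N_1+2)\eta}\rceil$ and $N_0\geq2N_1+10$. The right hand side is then $o(1)\,t^{-1/2+\eta_4}g_t(x)$.\qed

\section{Proof of Theorem \ref{theor:Main}}\label{sec:proof}

Let $T_k=64^kT_*$. By Proposition \ref{prop:start}, $\bP(T_k)$ holds with the bare parameters for $k\leq k(\epsilon)$, where $k(\epsilon)\to\infty$ as $\epsilon\downarrow0$. From there apply Theorem \ref{teo:step}. The increments \eqref{eq:increments} are summable, so the induction never stops and the parameters converge. Call the limits $\mu_c,\omega,\alpha,c,\gamma,\zeta$. They tend to the bare values as $\epsilon\downarrow0$.

From now on $z_t$ and $\cS_t$ refer to these limits. Let $T\geq T_*$ and $|\mu-\mu_c|\leq1/(128T)$, and use $\bP(T_k)$ for the scale $T_k\in[T,64T)$. Then \eqref{P0}--\eqref{P2} and Lemma \ref{lem:mart} hold up to time $T$. On $[T/4,T]$, \eqref{P3} holds up to a factor $1+o(1)$. By \eqref{eq:increments}, Lemma \ref{lem:CGL}(a) and interpolation, for $T/4\leq s\leq t\leq T$,
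\begin{equation}\label{eq:final}
z_t=\cS_{t-s}(z_s,\mu)+\cE,\qquad\|\cE\|_\infty\leq CT^{-\frac12-\frac\kappa5},\qquad\|\D\cE[v]\|_\infty\leq CT^{-\frac\kappa{20}}\|v\|_\infty.
\end{equation}
In particular, take $s=T/2$. The random field $Y_r=z_s(\xi_r)$ is surely bounded by $CT^{-1/2}$, and for all $r\geq0$ and $0\leq r'\leq s$
\begin{equation}\label{eq:pathwise}
Y_{r+r'}=\cS_{r'}(Y_r,\mu)+\cE(\xi_r)+\cM,
\end{equation}
where $\cM$ obeys Lemma \ref{lem:mart} conditionally on $\xi_r$.

\begin{proof}[Proof of (i)]
At $\mu=\mu_c$ the bound is \eqref{P0}. For $\mu<\mu_c$ take $T=1/(128(\mu_c-\mu))$, which is large if $\mu_1$ is small. For $t\leq T$ use \eqref{P0} again. For later times put
\[
a_k=\sup_x\|Y_{ks}(x)-Y'_{ks}(x)\|_p,\qquad b_k=\sup_x\|X_{ks}(x)-X'_{ks}(x)\|_p.
\]
By \eqref{eq:pathwise}, Lemma \ref{lem:CGL}(b), \eqref{eq:theta} and \eqref{P2},
\[
a_{k+1}\leq\theta'a_k+o(1)\,b_k,\qquad b_{k+1}\leq Ca_k+o(1)\,b_k,
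\]
where $\theta'<1$ is fixed and $o(1)$ refers to $T\to\infty$. Also $a_1,b_1\leq CT^{-1/2}$. So $b_k\leq CT^{-1/2}e^{-k/C}$, uniformly in the initial conditions, and the Markov property gives the bound at all times. Solutions started at time $-t$ are then Cauchy in $L^2$ as $t\to\infty$, with a limit independent of the initial condition. This gives existence and uniqueness of the invariant law.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $X$ be the stationary solution at $\mu_c$. It is an equivariant function of the Brownian motions, hence ergodic under lattice shifts. Since $z_t\to0$ uniformly, $Z$ is centred, and \eqref{eq:Clark} gives
\begin{equation}\label{eq:rep}
Z_t(x)=\sqrt\epsilon\int_{-\infty}^t\sum_y\partial_yz_{t-r}(X_r,x)\,\sigma(X_r(y))\,\de B_r(y).
\end{equation}
Conditioning this identity and using \eqref{P1} yields $\|z_s(X_0,x)\|_p\leq Cs^{-3/4+\eta}$.

\textit{STEP 1: the response kernel.} Put $k_t(x)=e^{-i\omega t}\partial_0z_t(X_0,x)$, so that $|k_t|\leq Ct^\eta G_t$ for $t\geq1$. For $T_*\leq s\leq t\leq2s$, formula \eqref{eq:final} gives
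\[
z_t(X_0)=\E\big[\cS_{t-s}(z_{s/2}(X_{s/2}))+\cE(X_{s/2})\bigm|X_0\big].
\]
Differentiate with respect to $X_0(0)$. The derivative $\D\cS_{t-s}$ is evaluated at a field of size $s^{-3/4+\eta}$. It can therefore be replaced by its value $e^{(t-s)(i\omega+\alpha\Delta)}$ at zero, with relative error $s^{-1/4+C\eta}$. Hence
\[
\|k_t(x)-e^{(t-s)\alpha\Delta}k_s(x)\|_2\leq C\min\big(s^{-d/2-\kappa/40},s^\eta G_t(x)\big)\leq Cs^{-2\delta}G_{4t}(x),
\]
with $\delta=\kappa/200$. By summation over dyadic times, the last bound holds for all $t\geq s$.

Summing over $x$ shows that $\chi_s=\sum_xk_s(x)$ has a limit $\chi$ in $L^2$, with $\|\chi-\chi_s\|_2\leq Cs^{-2\delta}$. Choosing $s=\sqrt t$ and using the heat kernel bound \eqref{eq:heat},
\begin{equation}\label{eq:kernel}
\|k_t(x)-\chi\,e^{t\alpha\Delta}(x)\|_2\leq C(1+t)^{-\delta}G_{4t}(x).
\end{equation}
Define $\Sigma^2=\E|\chi\sigma(X_0(0))|^2$. As $\epsilon\downarrow0$, the stationary field tends to zero by \eqref{P0} and Lemma \ref{lem:apriori}. So, for fixed $s$, $\chi_s\to e^{-i\omega_0s}\Pi e^{sA}=\Pi$. The bound on $\chi-\chi_s$ is uniform in $\epsilon$, and therefore $\Sigma\to|\Pi\sigma(0)|>0$.

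\textit{STEP 2: the two point function.} By \eqref{eq:rep}, \eqref{eq:kernel} and Ito's isometry,
\[
\E\big[Z_0(x)\overline{Z_0(0)}\big]=\epsilon\Sigma^2\int_0^\infty e^{2t(\Re\alpha)\Delta}(x)\,\de t+O(|x|^{2-d-2\delta}).
\]
The asymptotics of the lattice Green function give \eqref{eq:twopoint}.

\textit{STEP 3: averaging.} The same computation shows that the error in \eqref{eq:kernel} contributes $O(L^{-4\delta})$ to the variance of $\psi_L(t,f)$. Let $\Xi_{r,y}\in\CC^m$ be the space-time shift of $\chi\sigma(X_0(0))$, which is a function of $X_r$. Up to $o(1)$ in $L^2$,
\begin{gather*}
\psi_L(t,f)=\sqrt\epsilon\,L^{-\frac{d+2}2}\int_\R\sum_ye^{-i\omega r}H_L(r,y)\,\Xi_{r,y}\,\de B_r(y),\\
H_L(r,\cdot)=\mathbf 1_{r<L^2t}\,e^{(L^2t-r)\alpha\Delta}f(\cdot/L).
\end{gather*}
After diffusive rescaling, $H_L$ converges in $L^2(\R^{1+d})$ to $H=\mathbf 1_{r<t}\,e^{(t-r)\alpha\Delta}f$.

Take two such integrals, with limits $H$ and $H'$. By the ergodic theorem in $y$, the bracket of the first with the conjugate of the second converges in $L^1$ to $\epsilon\Sigma^2\int H\overline{H'}$. In the bracket without conjugation, the ergodic theorem again replaces $\Xi\cdot\Xi$ by its mean, but a factor $e^{-2i\omega L^2r}$ remains. This bracket vanishes by the Riemann--Lebesgue lemma. The central limit theorem for continuous martingales, applied to real linear combinations, gives the solution of \eqref{eq:SHE}.
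\end{proof}

\begin{proof}[Proof of (iii)]
Take $T=t_1L^2$, where $t_1>0$ is arbitrarily small and $128|a|t_1\leq1$. In \eqref{eq:pathwise} the last two terms are $o(1/L)$ in $L^2$, and $\cS_{r'}$ is Lipschitz with a summable kernel. The field $Y_0$ is deterministic. By iteration, for $r$ up to any fixed multiple of $L^2$, $Y_r$ is within $o(1/L)$ of its mean $z_{s+r}$, and
\[
z_{s+r+r'}=\cS_{r'}(z_{s+r},\mu)+o(1/L),\qquad r'\leq s.
\]
By Lemma \ref{lem:CGL}(a), the functions $\phi_L$ are bounded and asymptotically equicontinuous on compact subsets of $\{t\geq t_1\}$. Passing to the limit in the rescaled equation \eqref{eq:latticeCGL}, and letting $t_1\downarrow0$ along a diagonal subsequence, gives \eqref{eq:CGL}.

By \eqref{eq:Clark} and \eqref{P1}, the variance of $L^{1-d}\sum_xf(x/L)Z_{L^2t}(x)$ given $\mathcal F_{L^2t-s}$ is $O(L^{4-d+4\eta})$, which tends to zero. Its conditional mean is the same sum with $Y_{L^2t-s}$ in place of $Z_{L^2t}$. This proves the statement without expectation.

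For the datum $X^*$ every limit $\phi$ is constant in space, and $|\phi(t)|^{-2}\to0$ as $t\downarrow0$ by \eqref{P3}. Solving
\[
\partial_t|\phi|^{-2}=2\Re c-2a\Re\gamma\,|\phi|^{-2}
\]
gives \eqref{eq:amplitude}.
\end{proof}

\section{Appendix}\label{appendix}

\subsection{Preliminary estimates}

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
Work first in a finite box. By Ito's formula, convexity of $|w|^q$ and \textbf{H3.1}, the function $f=\max_x\E|X_t(x)|^q$ satisfies $\dot f\leq C-f^{1+2/q}/C$. This gives the first bound.

Each derivative of the flow solves a linear equation with drift $\Delta+\D b$, where $\D b$ is bounded above, and with a bounded noise coefficient. Its sources are products of lower derivatives at the same site. Their coefficients are bounded in the noise, and at most $C(1+|X_t(x)|)$ in the drift, whose $L^q$ norm is integrable at $t=0$. Gronwall's inequality for the $L^q$ norms, with weight $\exp(N\sum_i|y_i-x|)$, gives the second bound by induction on the order, with any rate $N$ in place of $2$. These summable bounds allow passage to infinite volume. They also justify the differentiations and the Ito formula used in the paper.

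The one-sided Lipschitz condition shows that the solutions with and without noise differ by $O(\sqrt\epsilon)$ in $L^q$, uniformly in the datum. Interpolation extends the convergence to derivatives, and a geometric mean with the bound of rate $4$ restores the exponential factor.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:CGL}]
A rotation removes $\omega$. Suppose first that $\alpha=1$ and $c=c_0$. Then $f=|z|^2$ satisfies
\[
\dot f\leq\Delta f+2(\mu-\hat\mu)\Re\gamma\,f-2\Re c_0\,f^2.
\]
The maximum principle bounds $\cS_t$ by $2Rh$, and by $C(c_0)t^{-1/2}$. By \textbf{H1.4},
\[
\Re\big[\bar v\,c_0(2|z|^2v+z^2\bar v)\big]\geq(2\Re c_0-|c_0|)|z|^2|v|^2\geq0.
\]
So the modulus of a solution $v$ of the linearized equation is a subsolution for $\Delta+(\mu-\hat\mu)\Re\gamma$. This is (b) with $\theta=0$.

For $\alpha$ near $1$ and any $N$, shifting the Fourier contour by $N/\sqrt{1+t}$ gives
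\begin{equation}\label{eq:heat}
|\nabla^ke^{t\alpha\Delta}(x)|\leq C(1+t)^{-(d+k)/2}e^{-N|x|/\sqrt{1+t}}.
\end{equation}
Hence $\partial_\alpha e^{t\alpha\Delta}=t\Delta e^{t\alpha\Delta}$ obeys the bound with $k=0$. On fields of size $O(Rh)$ the nonlinearity has Lipschitz constant $O(R^2/T)$. Duhamel's formula and Gronwall's inequality then give existence up to time $T$ for small $\vartheta$, and Lipschitz dependence on the parameters.

The series for $\partial_y\cS_t$ obtained by iterating Duhamel's formula is dominated by $CG_t$. In each term one uses the pointwise bound on the longest time interval and weighted $\ell^1$ bounds on the others. The same holds for its derivative in $(\alpha,c)$, so (b) persists when $\vartheta$ is small. Higher derivatives solve the same linear equation with sources $O(h^3g_t)$. The bounds on $\nabla^k\cS_t$ follow by induction on $k$, placing one difference on the kernel in Duhamel's formula on $[t/2,t]$.
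\end{proof}

\subsection{Proof of Proposition \ref{prop:start}}

Take $\epsilon=0$ in the first three steps, and write $w^{\rm s}=w-\iota\Pi w$ for the stable component. On homogeneous polynomials of degree $1$, $2$ or $3$, the operator $P\mapsto\D P\,Aw-i\omega_0P$ has the eigenvalue zero only for $\Pi w$ and $|\Pi w|^2\Pi w$, and it is simple in each case. So there is a polynomial $\mathfrak q(w,\mu)=\Pi w+O(|w|^2+|\mu||w|)$ with
\begin{equation}\label{eq:nf}
\D\mathfrak q\,b=(i\omega_0+\gamma_0\mu)\mathfrak q-c_0|\mathfrak q|^2\mathfrak q+O(|w|^4+|\mu||w|^2+\mu^2|w|).
\end{equation}

\textit{STEP 1: decay.} For convex $V$ one has $\partial_tV(X)\leq\Delta V(X)+\D V(X)b(X,\mu)$. All solutions are bounded at time $1$. By \textbf{H3.2} and comparison, for small $\mu$ they enter and stay in any given neighbourhood of $0$ after a bounded time.

Let $Q$ be a quadratic Lyapunov function for the stable part of $A$. For small $\delta>0$, the function $V_1=|\mathfrak q|^2+\delta Q(w^{\rm s})$ is convex and comparable to $|w|^2$ near $0$. By \eqref{eq:nf} it satisfies $\D V_1\,b\leq C|\mu|V_1-V_1^2/C$ there. Comparison gives
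\begin{equation}\label{eq:decay}
\|X_t\|_\infty\leq Ct^{-1/2},\qquad1\leq t\leq1/|\mu|.
\end{equation}
Let $X^*$ be a small nonzero constant in the centre eigenspace. Its trajectory stays in the cone $Q(w^{\rm s})\leq|\mathfrak q|^2$, where $\partial_t|\mathfrak q|^2\geq-C|\mu||\mathfrak q|^2-C|\mathfrak q|^4$. This gives the matching lower bound, for small $\mu$. So \eqref{P0} and \eqref{P3} hold, with $K_1$ independent of $\Lambda$.

\textit{STEP 2: Ginzburg--Landau approximation.} This step is a lattice version of a classical argument, see \cite{Sch}. Fix $R$, and let $h=T^{-1/2}$, $\|X\|_\infty\leq Rh$, $|\mu|\leq h^2$ and $t\leq T$. It is claimed that, for large $T$,
\begin{equation}\label{eq:GL}
X_t=\iota\cS_t(\Pi X,\mu)+e^{t(\Delta+A)}X^{\rm s}+O(h^2\log T).
\end{equation}
The same bound holds for four derivatives of the remainder in $T$-directions. If the first direction has $\nu=0$ and a factor $e^{-|x-y|/\sqrt T}$, the derivative has this factor too.

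Use the unknowns $(\mathfrak q(X_t,\mu),X_t^{\rm s})$ and the norm
\[
h^{-1}\sup_{t\leq T}\big(\|f_t\|_\infty+\sqrt{1+t}\,\|\nabla f_t\|_\infty\big).
\]
The first unknown solves the bare equation \eqref{eq:latticeCGL} with two extra terms: the remainder in \eqref{eq:nf}, and $\D\mathfrak q\,\Delta X-\Delta\mathfrak q(X)$, which is quadratic in $\nabla X$. On bounded sets of the norm they are $O(h^4+h^2/(1+t))$. By \eqref{eq:heat}, their Duhamel integral has norm $O(h\log T)$. The second unknown solves $\dot f=(\Delta+A)f$ with a source $O(|X|^2+|\mu||X|)$. By exponential stability its Duhamel integral has norm $O(h)$.

The extra terms are smooth local functions. So the same estimates hold for their derivatives, also when one argument and the value carry the weight. For the unperturbed integral equation, the linearization has a bounded inverse by Gronwall's inequality, with or without the weight. The implicit function theorem proves the claim.

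Starting \eqref{eq:GL} at time $s\geq T/\Lambda$, as \eqref{eq:decay} permits, gives \eqref{P4} with error $O(h^2\log T)$.

\textit{STEP 3: derivatives.} Let $a_j(t)$ be the best constant in \eqref{P1} at time $t$, for $|\mu|\leq1/t$. Apply \eqref{eq:GL} on $[t/\Lambda,t]$. The chain rule computation leading to \eqref{eq:contraction} now works for all $j\leq4$. For $\Lambda$ and then $t$ large it gives
\[
a_j(t)\leq\tfrac34\,a_j(t/\Lambda)+C\Big(1+\sum_{i<j}a_i(t/\Lambda)\Big)^j.
\]
The functions $a_j$ are locally bounded by Lemma \ref{lem:apriori}, hence bounded by induction on $j$. This is \eqref{P1}, with a constant independent of $T$.

In a $t$-direction, the source in the equation for $\partial X^{\rm s}$ is $O(t^{-1+\eta})$ on $[t/2,t]$. So $\partial X^{\rm s}_t=O(t^{-1+\eta})$. Since $X_t=\iota u_t+X_t^{\rm s}$, \eqref{P2} holds with $K=\|\iota\|$.

\textit{STEP 4: small noise.} Choose $K_1$, $K_0$ and $T_*$ so that the preceding bounds hold with a factor $2$ to spare, apart from the constant $K$. Fix $T\geq T_*$. By Lemma \ref{lem:apriori}, $X_t$, $u_t$ and their derivatives converge as $\epsilon\downarrow0$, uniformly in the datum and in $t\leq T$, and with the weights $g_t$. So \eqref{P0}, \eqref{P1}, \eqref{P3} and \eqref{P4} persist for small $\epsilon$. The bound on the derivative of $X_t-\iota u_t$ persists too, and gives \eqref{P2} with the same $K$.\qed

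\end{document}
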